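# Small-time global controllability of the harmonic map heat flow from the circle to the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the harmonic map heat flow from the circle to $\mathbb S^k$, $k\ge2$, can be steered from any finite-energy state exactly to any harmonic map, in any positive time, by a control supported in any given arc. Coron and Xiang had proved this in large time, and in small time when the initial state is itself harmonic. Our proof sends a fast front through the uncontrolled region. Behind the front the solution winds rapidly around the sphere, and the plane in which it winds can be controlled exactly.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and let $\omega\subset\mathbb T$ be open and nonempty. We study the control system
$$
\phi_\tau=\phi_{xx}+|\phi_x|^2\phi+\mathbf 1_\omega\big(f-(f\cdot\phi)\phi\big),\qquad \phi(\tau,x)\in\mathbb S^k\subset\mathbb R^{k+1}. \tag{1}
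$$
We call (1) with $f=0$ the *free equation*. Its steady states are the harmonic maps $\mathbf a\cos nx+\mathbf b\sin nx$, with $\mathbf a,\mathbf b$ orthonormal and $n\ge0$ an integer. For $k=2$, (1) is the Landau–Lifshitz equation without precession, $\phi_\tau=-\phi\times(\phi\times h)$, with effective field $h=\phi_{xx}+\mathbf 1_\omega f$.

### Previous results

The best known results on (1) are due to Coron and Xiang [6]. They proved:

- local exact controllability to constant states in arbitrarily small time;
- global exact controllability to harmonic maps in sufficiently large time;
- exact controllability in arbitrarily small time between two homotopic harmonic maps, for any compact target.

For general data, their proof waits for dissipation to bring the solution near a harmonic map, uses the control to cross that energy level, and repeats. This leaves open whether general data can be controlled in arbitrarily small time.

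The analogous statement is false for the viscous Burgers equation with two boundary controls [10] and for superlinear dissipative heat equations [3]. Other work on geometric flows treats external fields under a geometric restriction on the data [13], low-mode forcing [15], the Landau–Lifshitz–Gilbert equation under small-energy or hemisphere assumptions [12], and corotational blow-up on the disk [16]. To our knowledge, the small-time question for (1) has remained open.

### New results

**Theorem 1.** *Let $k\ge2$, let $\omega\subset\mathbb T$ be open and nonempty, and let $T>0$. For every $\phi_0\in H^1(\mathbb T;\mathbb S^k)$ and every harmonic map $\gamma:\mathbb T\to\mathbb S^k$, there is a control $f\in L^\infty((0,T)\times\mathbb T;\mathbb R^{k+1})$ such that the solution of (1) with $\phi(0)=\phi_0$ satisfies $\phi(T)=\gamma$.*

There is no restriction on the energy or the image of $\phi_0$. For $k=1$ the statement fails because the degree is conserved. The main step is the following result on the free equation.

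**Theorem 2.** *Let $k\geq 2$, let $\bar\phi:(-\tau_0,\tau_0)\times\mathbb R\to\mathbb S^k$ be a real-analytic solution of the free equation, and let $J$ be a compact interval. For every sufficiently small $\tau_1>0$ there is a smooth solution $\phi:[0,\tau_1]\times J\to\mathbb S^k$ of the free equation such that $\phi=\bar\phi$ for $\tau\le\tau_1/7$ and $\phi(\tau_1,J)$ lies in a great circle.*

### Method and credit

Our method has a parallel in the work of Côte, Courtès, Ferrière and Privat [7] on minimal-time switching of a single spin. Following [1], they use flatness: one chooses the trajectory and reads off the control. They also show that fast optimal trajectories are almost great circles, because the equation for the plane of motion does not contain the large parameter [7, §6].

A similar mechanism appears here, with space as the evolution variable. The free equation gives $(\phi\wedge\phi_x)_x=\phi\wedge\phi_\tau$, in which the large term $|\phi_x|^2$ is absent. So where $|\phi_x|$ is very large, the plane of $\phi\wedge\phi_x$ hardly depends on $x$, and it can be controlled from a distance.

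We create such a region with a travelling wave, in the spirit of the return method [5] and of [9]. Behind its front we solve for the speed $|\phi_x|$ forward in time, and for the normal velocity *sideways*, as a Cauchy problem in space. Sideways solution in Gevrey classes is familiar for the linear heat equation [14]. The main new tool is the Fourier weight (7), in which both problems can be solved together.

The moving frames are of Hasimoto type, as in [4]. The final reduction to the linear heat equation along great circles, with a deformation inside $\omega$, follows [6].

## 2. Coordinates and moving frames

Sections 2–4 prove Theorem 2. By translation and parabolic scaling we may take $J=[3,4]$. Write $\tau_1=7\varepsilon$ and define $(t,y)$ by
$$
\tau=\varepsilon^2t,\qquad x=\varepsilon(t-y).
$$
The free equation becomes
$$
P\phi=|\phi_y|^2\phi,\qquad P=\partial_t+\partial_y-\partial_y^2, \tag{2}
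$$
on the parallelogram
$$
\Omega=\{0\le\varepsilon t\le7,\ \ 3\le\varepsilon(t-y)\le4\}.
$$
Put $r=r(y)=\delta e^y$, where $\delta\in(0,1]$ will be a small constant. Since $Pr=0$, the map $\mathbf a\cos r+\mathbf b\sin r$ solves (2). This is the travelling wave. We call $y\le0$ the region *ahead* of the front and $y\ge0$ the region *behind* it.

For vectors $z,z'$ and skew-symmetric matrices $Z,Z'$, put
$$
z\wedge z'=zz'^T-z'z^T,\qquad \mathsf M(z,Z)=\begin{pmatrix}0&-z^T\\ z&Z\end{pmatrix}.
$$
Then
$$
[\mathsf M(z,Z),\mathsf M(z',Z')]=\mathsf M\big(Zz'-Z'z,\ [Z,Z']-z\wedge z'\big).
$$

Let $F(t,y)\in SO(k+1)$ have first column $\phi$, and write
$$
F_y=F\,\mathsf M(Q,\Gamma),\qquad F_t=F\,\mathsf M(p,A). \tag{3}
$$
Equation (2) and the identity $F_{yt}=F_{ty}$ are equivalent to
$$
p=Q_y+\Gamma Q-Q,\qquad Q_t+AQ=p_y+\Gamma p,\qquad A_y=\Gamma_t-[\Gamma,A]+Q\wedge p. \tag{4}
$$
Conversely, let a smooth solution of (4) be given on a convex region. By the Frobenius theorem, (3) has a unique solution with a prescribed value in $SO(k+1)$ at one point. Its first column solves (2).

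We use a different gauge on each side of the front. Split $\mathbb R^k=\mathbb Re_1\oplus\mathbb R^{k-1}$.

**Lemma 3.** *(a) If $\Gamma=0$ and $p=Q_y-Q$, then (4) is equivalent to*
$$
PQ=-AQ,\qquad A_y=Q\wedge Q_y. \tag{5}
$$

*(b) Suppose that $R>0$, $v\in\mathbb R^{k-1}$ and $B\in\mathfrak{so}(k-1)$ satisfy*
$$
\begin{aligned}
PR&=-R^{-1}|v|^2,\\
Pv&=\big(R^2+2(\log R)_{yy}-R^{-2}|v|^2-B\big)v,\\
B_y&=R^{-2}\,v\wedge v_y .
\end{aligned} \tag{6}
$$
*Put $b=R^{-1}v_y+R^{-2}(R_y-R)v$. Then (4) holds with*
$$
Q=Re_1,\qquad p=(R_y-R,\,v),\qquad \Gamma=\mathsf M(v/R,0),\qquad A=\mathsf M(b,B).
$$

*Proof.* Part (a) is immediate. For (b), put $c=v/R$ and $\ell=R_y/R$. The first equation of (4) holds because $\Gamma Q=(0,v)$. The second reads
$$
(R_t,\,Rb)=\big(R_{yy}-R_y-c\cdot v,\ \ v_y+(\ell-1)v\big).
$$
This is the equation for $R$ together with the definition of $b$. The third reads
$$
b_y=c_t+Bc-Rv,\qquad B_y=c\wedge b.
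$$
Here $c\wedge b=R^{-2}v\wedge v_y$. The definition of $b$ and the equation for $R$ give
$$
Rb_y=v_{yy}-v_y+(\ell_y-\ell^2+\ell)v,\qquad
Rc_t=v_t-(\ell_y+\ell^2-\ell-R^{-2}|v|^2)v.
$$
Hence $b_y=c_t+Bc-Rv$ is the equation for $v$ in (6). ∎

## 3. Two linear problems

### 3.1. The weight

Write $g(t)=\int e^{it\xi}\hat g(\xi)\,d\xi$. Put $\Lambda(\xi)=1+|\xi|^{1/2}$ and $y_+=\max(y,0)$, and define
$$
m(y,\xi)=|\xi|^{2/3}+\int_{y_+}^\infty\min\Big\{\sqrt{|\xi|/2},\ \frac{|\xi|}{2r(z)}\Big\}\,dz, \tag{7}
$$
$$
\|g\|_{y,j}=\int e^{m(y,\xi)}\Lambda(\xi)^j|\hat g(\xi)|\,d\xi .
$$
If $g$ also depends on $y$, then $\|g\|_{y,j}$ denotes the norm of $g(\cdot,y)$.

The minimum in (7) is at most $|\xi|^{2/3}r(z)^{-1/3}$. Therefore
$$
|\xi|^{2/3}\le m\le(1+3\delta^{-1/3})|\xi|^{2/3},\qquad 0\le-\partial_ym\le\sqrt{|\xi|/2}. \tag{8}
$$
As a function of $|\xi|$, $m$ is increasing, concave and zero at the origin, so it is subadditive in $\xi$. The function $\Lambda$ is both subadditive and submultiplicative. Hence, for $j\ge0$,
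$$
\|gh\|_{y,j}\le\|g\|_{y,j}\|h\|_{y,j},\qquad
\|gh\|_{y,1}\le\|g\|_{y,1}\|h\|_{y,0}+\|g\|_{y,0}\|h\|_{y,1}. \tag{9}
$$

### 3.2. Spaces

Functions in the following spaces are real. On each closed half-line $y\le0$ and $y\ge0$, their Fourier transforms in $t$ are required to be continuous in $y$ with values in $L^1(d\xi)$. The same is required of the $y$-derivatives appearing in the norms. The spaces are complete by Fatou's lemma.

The space $\mathcal U$ consists of pairs $u=(u_1,u_\perp)$. The scalar $u_1$ is defined for all $y$ and is $C^1$ across $y=0$. The component $u_\perp\in\mathbb R^{k-1}$ is defined for $y\le0$ and vanishes at $y=0$. Behind the front, $u$ means $u_1$. The norm is
$$
\|u\|_{\mathcal U}=\sup_{y}e^{-y/2}\sum_{j=0}^2\|\partial_y^ju\|_{y,2-j}+\sup_{y\ge0}\|u_1\|_{y,0}.
$$

The space $\mathcal S$ consists of pairs $S=(S^-,S^+)$, with $S^-\in\mathbb R^k$ defined for $y\le0$ and $S^+\in\mathbb R$ defined for $y\ge0$. The norm is
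$$
\|S\|_{\mathcal S}=\sup_{y\le0}e^{-y/2}\|S^-\|_{y,1}
+\sup_{y\ge0}\big(e^{-y/4}\|S^+\|_{y,1}+e^{y/2}\|S^+\|_{y,0}\big).
$$

The spaces $\mathcal V$ and $\mathcal G$ consist of $\mathbb R^{k-1}$-valued functions on $y\ge0$, with norms
$$
\|v\|_{\mathcal V}=\sup_{y\ge0}\Big(e^{-y/8}\|v\|_{y,0}+e^{-9y/8}\big(\|v\|_{y,1}+\|v_y\|_{y,0}\big)\Big),
\qquad
\|G\|_{\mathcal G}=\sup_{y\ge0}e^{-9y/8}\|G\|_{y,0}.
$$

### 3.3. The forward problem

**Lemma 4.** *There is a linear operator $\mathcal K:\mathcal S\to\mathcal U$, bounded independently of $\delta$, such that $u=\mathcal KS$ satisfies $Pu=S^-$ for $y<0$ and $Pu_1=S^+$ for $y>0$. If $S=0$ for $t\le t_0$, then $u=0$ for $t\le t_0$.*

*Proof.* Let $\kappa=\sqrt{1/4+i\xi}$, with positive real part. Then
$$
\operatorname{Re}\kappa\ge\max\{1/2,\sqrt{|\xi|/2}\},\qquad |\kappa|\ge\Lambda/3.
$$
Define each component of $u$ by $\hat u(\xi,y)=\int g(\xi,y,z)\hat S(\xi,z)\,dz$, where
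$$
g=e^{(y-z)/2}\,\frac{e^{-\kappa|y-z|}}{2\kappa}\quad\text{for }u_1,\qquad
g=e^{(y-z)/2}\,\frac{e^{-\kappa|y-z|}-e^{\kappa(y+z)}}{2\kappa}\quad\text{for }u_\perp .
$$
The integral is over $\mathbb R$ in the first case and over $z\le0$ in the second. These are the Green functions of $i\xi+\partial_y-\partial_y^2$ on the line and on the Dirichlet half-line. The support statement follows from
$$
\frac{e^{-\kappa d}}{2\kappa}=\int_0^\infty e^{-it\xi}\,\frac{e^{-t/4-d^2/(4t)}}{\sqrt{4\pi t}}\,dt\qquad(d\ge0).
$$

Both kernels satisfy $\Lambda|g|+|g_y|\le5e^{(y-z)/2-\operatorname{Re}\kappa\,|y-z|}$. By (8), $m(y,\xi)-m(z,\xi)\le\operatorname{Re}\kappa\,|y-z|$. This difference is nonpositive if $z\le y_+$. Thus
$$
e^{m(y,\xi)-m(z,\xi)}\big(\Lambda|g|+|g_y|\big)\le5e^{(y-z)/2}\times
\begin{cases}1&\text{always},\\ e^{-|y-z|/2}&\text{if }z\le y_+.\end{cases} \tag{10}
$$
It follows that
$$
e^{-y/2}\big(\|u\|_{y,2}+\|u_y\|_{y,1}\big)
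\le10\,\|S\|_{\mathcal S}\Big(\int_{-\infty}^0e^{-|y-z|/2}dz+\int_0^\infty e^{-z/4}dz\Big)\le80\,\|S\|_{\mathcal S}.
$$
The left side of (10) is also at most $5$ for all $y,z$, so
$$
\|u_1\|_{y,0}\le5\int_{\mathbb R}\|S\|_{z,0}\,dz\le20\,\|S\|_{\mathcal S}.
$$
The bound on $u_{yy}$ follows from $u_{yy}=u_t+u_y-S$. The required continuity follows by dominated convergence. ∎

### 3.4. The sideways problem

**Lemma 5.** *The Cauchy problem*
$$
(P-r^2)v=G\quad(y>0),\qquad v|_{y=0}=v^0,\qquad v_y|_{y=0}=v^1
$$
*has a solution $v=\mathcal L(v^0,v^1,G)$, linear in the data, with*
$$
\|v\|_{\mathcal V}\le C_\delta\big(\|v^0\|_{0,1}+\|v^1\|_{0,0}+\|G\|_{\mathcal G}\big).
$$
*If $v^0$, $v^1$ and $G$ vanish for $t$ in an open interval $I$, then so does $v$.*

*Proof.* Since $\partial_y^2-\partial_y=r^2\partial_r^2$, the Fourier transform of the equation is
$$
\hat v_{rr}=\mu^2\hat v-r^{-2}\hat G,\qquad \mu^2=-1+i\xi/r^2,\quad \operatorname{Re}\mu\ge0.
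$$
We solve this ordinary differential equation for each $\xi$. The quantity $|\mu|^4=1+\xi^2/r^4$ is nonincreasing in $r$, and $2(\operatorname{Re}\mu)^2=\sqrt{1+\xi^2/r^4}-1$. Hence
$$
r\operatorname{Re}\mu\le\min\Big\{\sqrt{|\xi|/2},\ \frac{|\xi|}{2r}\Big\}=-\partial_ym. \tag{11}
$$
Let $\mathcal E=(|\mu|^2|\hat v|^2+|\hat v_r|^2)^{1/2}$. Using $\big||\mu|^2+\mu^2\big|=2|\mu|\operatorname{Re}\mu$, we find
$$
\partial_r\mathcal E^2\le2\operatorname{Re}\big[(|\mu|^2+\mu^2)\hat v\,\overline{\hat v_r}\big]+2r^{-2}|\hat G||\hat v_r|
\le2(\operatorname{Re}\mu)\,\mathcal E^2+2r^{-2}|\hat G|\,\mathcal E.
$$
By (11), $\partial_y(e^m\mathcal E)\le r^{-1}e^m|\hat G|$. Integration in $y$ and $\xi$ gives
$$
\int e^{m(y,\xi)}\mathcal E\,d\xi\le C_\delta\big(\|v^0\|_{0,1}+\|v^1\|_{0,0}\big)+8\delta^{-1}e^{y/8}\|G\|_{\mathcal G}.
$$
The estimate follows because $|\hat v|\le\mathcal E$, $|\xi|^{1/2}|\hat v|\le r\mathcal E$ and $|\hat v_y|\le r\mathcal E$. Continuity again follows by dominated convergence.

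For the support statement we use Holmgren's theorem [11, Theorem 8.6.5]. It says that a distribution solution of a homogeneous linear equation with analytic coefficients, which vanishes on one side of a noncharacteristic $C^1$ hypersurface, vanishes near that hypersurface.

Extend $v$ by zero to $y<0$. It then solves $(P-r^2)v=0$ on $I\times\mathbb R$. Suppose that $(t_0,y_0)\in\operatorname{supp}v$ with $[t_0-d,t_0+d]\subset I$, $d>0$. Choose $N>y_0/d^2$ and minimize $y+N(t-t_0)^2$ over $\operatorname{supp}v\cap\{|t-t_0|\le d\}$. The minimum is attained at a point with $|t-t_0|<d$. The level curve through that point is noncharacteristic, which contradicts Holmgren's theorem. ∎

The slope of $m$ is constrained from both sides. It must dominate the sideways growth rate in (11), and it must not exceed the forward decay rate $\operatorname{Re}\kappa$ used in (10). Rapid winding makes the first rate integrable in $y$. For this reason our estimates do not depend on the length $1/\varepsilon$ of the rescaled interval.

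## 4. Proof of Theorem 2

### 4.1. Cutoffs and the given solution

Fix the following cutoffs:

- $\chi_0$, of Gevrey order $5/4$, supported in $[1,6]$ and equal to $1$ on $[2,5]$;
- $\beta$, of Gevrey order $5/4$, compactly supported and equal to $1$ on $[-1,8]$;
- $\zeta=\zeta(y)$, smooth, equal to $0$ for $y\le-1$ and to $1$ near $y=0$.

Put $\chi(t)=\chi_0(\varepsilon t)$. Constants $C_0$ depend only on $k$ and $\chi_0$. Constants $C$ may also depend on $\delta,\bar\phi,\beta,\zeta$, but not on $\varepsilon$ or on the radius $\eta$ introduced below.

Suppose that $g$ is supported in a fixed compact set and satisfies $|g^{(n)}|\le M^{n+1}n!^{5/4}$ for all $n$. Then $|\hat g(\xi)|\le M'e^{-c|\xi|^{4/5}}$, with $M',c>0$ depending only on $M$ and that set. By (8),
$$
\|g(\varepsilon\,\cdot)\|_{0,3}=\int e^{m(0,\varepsilon\xi)}\Lambda(\varepsilon\xi)^3|\hat g(\xi)|\,d\xi \tag{12}
$$
is bounded uniformly for such $g$ and for $\varepsilon\le1$. For fixed $g$ it tends to $\|\hat g\|_{L^1}$ as $\varepsilon\to0$. So, once $\varepsilon$ is small in terms of $\delta$,
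$$
\|\chi\|_{0,3}\le C_0,\qquad \|\chi_t\|_{0,1}\le C\varepsilon. \tag{13}
$$

Choose an analytic frame $\bar F=(\bar\phi,\bar E)\in SO(k+1)$ with $\bar E^T\bar E_x=0$. It is obtained by parallel transport, first along $x=0$ and then in $x$. Define
$$
\bar Q=-\varepsilon\,\beta(\varepsilon t)\beta(x)\,\bar E^T\bar\phi_x,\qquad
\bar A=\varepsilon^2\beta(\varepsilon t)\beta(x)\,\bar E^T\bar E_\tau .
$$
For small $\varepsilon$ these are defined for all $(t,y)$. On $\Omega$ they are the coefficients of $\bar F$ in (3), with $\Gamma=0$. Hence they solve (5) there.

In terms of $s=\varepsilon t$ we have $(\tau,x)=(\varepsilon s,\,s-\varepsilon y)$. On the support of the cutoffs this point stays in a fixed compact set on which $\bar F$ is analytic. Thus $\varepsilon^{-1}\partial_y^j\bar Q$, for $j\le2$, and $\varepsilon^{-1}\bar A$ satisfy the above Gevrey bounds in $s$, uniformly in $y$ and $\varepsilon$. By (12),
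$$
\sum_{j=0}^2\|\partial_y^j\bar Q\|_{y,3}+\|\bar A\|_{y,3}\le C\varepsilon\qquad(y\le0). \tag{14}
$$

### 4.2. The fixed-point map

Let $\varepsilon\le\eta\le\delta/2$, and let $\|u\|_{\mathcal U},\|v\|_{\mathcal V}\le\eta$.

Ahead of the front, define
$$
Q=\bar Q+\chi(re_1-\zeta\bar Q)+u,\qquad
a=\int_{-\infty}^y(Q\wedge Q_y-\bar Q\wedge\bar Q_y)\,dz,\qquad A=\bar A+a,
$$
$$
S^-=-P\big[\chi(re_1-\zeta\bar Q)\big]-\bar A(Q-\bar Q)-aQ.
$$
Write $A|_{y=0}=\mathsf M(b^-,B^-)$.

Behind the front, define
$$
R=r+u_1,\qquad B=B^-+\int_0^yR^{-2}\,v\wedge v_y\,dz,\qquad S^+=-R^{-1}|v|^2,
$$
$$
W=2ru_1+u_1^2+2(\log R)_{yy}-R^{-2}|v|^2-B.
$$
Here $R\ge r/2>0$, since $|u_1|\le\eta\le\delta/2$.

At $y=0$, define
$$
v^0=\chi\,\partial_yu_\perp,\qquad
v^1=\chi\,\big(Rb^--R^{-1}(R_y-R)\,\partial_yu_\perp\big). \tag{15}
$$

We look for a fixed point of
$$
\Phi(u,v)=(\Phi_1,\Phi_2)=\big(\mathcal K(S^-,S^+),\ \mathcal L(v^0,v^1,Wv)\big).
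$$
Where $\chi=1$, the data (15) will make the two sides match. Where $\chi\ne1$ the two sides need not match, but at those times the front lies outside $\Omega$.

**Lemma 6.** *Let $\Delta$ denote the difference between the values at two pairs $(u,v)$ as above, and put $D=\|\Delta u\|_{\mathcal U}+\|\Delta v\|_{\mathcal V}$. Then $\|\Phi(0,0)\|_{\mathcal U\times\mathcal V}\le C\varepsilon$, and*
$$
\|\Delta\Phi_1\|_{\mathcal U}\le C_0\delta^2\|\Delta u\|_{\mathcal U}+C\eta D,\qquad
\|\Delta\Phi_2\|_{\mathcal V}\le C\|\Delta u\|_{\mathcal U}+C\eta D.
$$

*Proof.* **Ahead of the front.** Here the weight does not depend on $y$. We measure all terms in the algebra norm $\|\cdot\|_{0,1}$.

Write $Q=w+Q_*$, with $w=\chi re_1+u$ and $Q_*=(1-\chi\zeta)\bar Q$. Then $w$ and $w_y$ are $O(e^{y/2})$, while $Q_*$ and $\partial_yQ_*$ are $O(\varepsilon)$. We have $a=a_1+a_2+a_3$, where
$$
a_1=\int_{-\infty}^y\chi r\,e_1\wedge(u_y-u)\,dz,\qquad a_2=\int_{-\infty}^yu\wedge u_y\,dz,
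$$
$$
a_3=\int_{-\infty}^y\Big(w\wedge\partial_yQ_*+Q_*\wedge w_y+\big(Q_*\wedge\partial_yQ_*-\bar Q\wedge\bar Q_y\big)\Big)dz.
$$
The last difference is supported in $-1\le z\le0$. By (9), (13) and (14),
$$
\|a_1\|_{y,1}\le C_0\delta e^{3y/2}\|u\|_{\mathcal U},\qquad
\|a_2\|_{y,1}\le C_0e^{y}\|u\|_{\mathcal U}^2,\qquad
\|a_3\|_{y,1}\le C\varepsilon e^{y/2}(1+\|u\|_{\mathcal U}).
$$
These three terms are respectively linear, quadratic and affine in $u$. Now
$$
-S^-=a_1\chi re_1+\big[a_1u+a_2w\big]
+\big[\chi_tre_1-P(\chi\zeta\bar Q)+\bar A(w-\chi\zeta\bar Q)+a_3w+aQ_*\big].
$$
In the norm $\sup_{y\le0}e^{-y/2}\|\cdot\|_{y,1}$, the three parts are bounded as follows.

- The first is linear in $u$, with operator norm at most $C_0\delta^2$.
- The second consists of bounded quadratic and cubic terms in $u$. Its Lipschitz constant is at most $C\eta$.
- Every term in the third has a factor $O(\varepsilon)$ and a factor $O(e^{y/2})$. Its size and its Lipschitz constant are at most $C\varepsilon$.

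We also obtain $\|A|_{y=0}\|_{0,1}\le C(\varepsilon+\|u\|_{\mathcal U})$ and $\|\Delta A|_{y=0}\|_{0,1}\le C\|\Delta u\|_{\mathcal U}$.

**Behind the front.** We have $\|u_1/r\|_{y,2}\le\eta/\delta\le1/2$. By a Neumann series, multiplication by $R^{-1}$ has operator norm at most $Ce^{-y}$ for each of the norms $\|\cdot\|_{y,j}$, $j\le2$. Likewise, multiplication by $\Delta(R^{-1})$ has operator norm at most $Ce^{-y}\|\Delta u\|_{\mathcal U}$.

The two inequalities in (9) give
$$
\|S^+\|_{y,0}\le C\eta^2e^{-3y/4},\qquad \|S^+\|_{y,1}\le C\eta^2e^{y/4},\qquad
\|R^{-2}v\wedge v_y\|_{y,0}\le C\eta^2e^{-3y/4}.
$$
Since $m$ is nonincreasing in $y$, the last bound gives $\|B\|_{y,0}\le C\eta$. Next,
$$
(\log R)_{yy}=R^{-1}(\partial_y^2u_1-\partial_yu_1)-R^{-2}(r+\partial_yu_1)(\partial_yu_1-u_1),
$$
so $\|(\log R)_{yy}\|_{y,0}\le C\eta e^{-y/2}$. Together with $\|u_1\|_{y,0}\le\eta$, these estimates yield
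$$
\|W\|_{y,0}\le C\eta e^y,\qquad \|Wv\|_{\mathcal G}\le C\eta^2.
$$
Each expression is built from products of the factors just estimated. Taking differences one factor at a time gives
$$
\|(0,\Delta S^+)\|_{\mathcal S}+\|\Delta(Wv)\|_{\mathcal G}\le C\eta D.
$$

**At the front.** From (15), the identity $R_y-R=\partial_yu_1-u_1$, and the bounds on $A|_{y=0}$,
$$
\|v^0\|_{0,1}+\|v^1\|_{0,0}\le C(\varepsilon+\|u\|_{\mathcal U}),\qquad
\|\Delta v^0\|_{0,1}+\|\Delta v^1\|_{0,0}\le C\|\Delta u\|_{\mathcal U}.
$$
At $(u,v)=(0,0)$, both $S^+$ and $Wv$ vanish. Lemmas 4 and 5 complete the proof. ∎

We now choose the parameters.

1. Fix $\delta$ so that $C_0\delta^2\le1/4$. This fixes the constant $C\ge1$ in Lemma 6.
2. Give $\mathcal U\times\mathcal V$ the norm $\|u\|_{\mathcal U}+\|v\|_{\mathcal V}/(4C)$. The Lipschitz constant of $\Phi$ is then at most $1/2+8C^2\eta$. Fix $\eta\le\delta/2$ so that this is at most $3/4$.
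3. Take $\varepsilon$ small enough that $\Phi$ preserves the closed ball of radius $\eta/(4C)$.

Consider the closed subset of this ball defined by
$$
u=0\ \text{ for }\varepsilon t\le1,\qquad v=0\ \text{ for }\varepsilon t\notin[1,6]. \tag{16}
$$
On this subset, $S^\pm$ vanish for $\varepsilon t\le1$, while $v^0$, $v^1$ and $Wv$ vanish for $\varepsilon t\notin[1,6]$. By the support statements in Lemmas 4 and 5, $\Phi$ preserves the subset. Hence $\Phi$ has a fixed point $(u,v)$ satisfying (16).

### 4.3. Reconstruction of the map

**Regularity.** The factor $e^{|\xi|^{2/3}}$ in the norms implies that all $t$-derivatives of $u,u_y,a,v,v_y,B$ are continuous on their closed half-planes. Let $Z=(u,u_y,a)$ ahead of the front and $Z=(u_1,\partial_yu_1,v,v_y,B)$ behind it. On each side, the equations have the form $Z_y=\mathcal N(t,y,Z,Z_t)$ with $\mathcal N$ smooth. By induction, $Z$ is smooth up to $y=0$ on each side.

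**The equations.** Let $\Omega^\pm=\Omega\cap\{\pm y\ge0\}$. Both sets are convex. On $\Omega^-$ the pair $(\bar Q,\bar A)$ solves (5), and $Pu=S^-$. Therefore
$$
PQ=-\bar A\bar Q-\bar A(Q-\bar Q)-aQ=-AQ,\qquad A_y=Q\wedge Q_y.
$$
On $\Omega^+$, the equations $Pu_1=S^+$ and $(P-r^2)v=Wv$, together with the definition of $B$, are exactly (6).

Lemma 3 now gives frames $F^\pm$ on $\Omega^\pm$ whose first columns solve (2). Normalize $F^-=\bar F$ at one point with $t=0$. For $\varepsilon t\le1$ we have $(Q,A)=(\bar Q,\bar A)$ by (16), so $F^-=\bar F$ there.

**Matching.** On the segment $\Sigma=\Omega\cap\{y=0\}$ we have $3\le\varepsilon t\le4$, so $\chi=1$. Just ahead of $\Sigma$ we therefore have $Q=re_1+u$. Since $u_\perp=0$ on $\Sigma$, the values from the side $y\le0$ are
$$
Q=Re_1,\qquad p=(R_y-R,\ \partial_yu_\perp),\qquad A=\mathsf M(b^-,B^-).
$$
From the other side, (15) gives $v=\partial_yu_\perp$ and $b=b^-$, and $B=B^-$ by definition. Thus $Q$, $p$ and $A$ agree on $\Sigma$.

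Normalize $F^+=F^-$ at one point of $\Sigma$. The equation $F_t=F\,\mathsf M(p,A)$ gives $F^+=F^-$ on all of $\Sigma$. Since $Q$ and $p$ also agree there, the first columns form a $C^1$ map $\phi:\Omega\to\mathbb S^k$. On both sides,
$$
\phi_{yy}=\phi_t+\phi_y-|\phi_y|^2\phi.
$$
By induction, all one-sided derivatives agree on $\Sigma$. So $\phi$ is a smooth solution of (2) on $\Omega$, equal to $\bar\phi$ for $\tau\le\varepsilon$.

**The final state.** The segment $\Omega\cap\{\varepsilon t=7\}$ lies in $\Omega^+$, and $v=0$ on it by (16). Hence $\Gamma=0$ and $Q=Re_1$ there. If $E_1$ is the second column of $F^+$, then (3) gives
$$
\phi_y=RE_1,\qquad \partial_yE_1=-R\phi.
$$
Thus $\phi\wedge E_1$ is constant along the segment, and $\phi(\tau_1,J)$ lies in a great circle. This proves Theorem 2. ∎

## 5. Proof of Theorem 1

Choose a closed arc $J\ne\mathbb T$ whose interior contains $\mathbb T\setminus\omega$.

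**Step 1: free evolution.** By standard semilinear parabolic theory, (1) is locally well posed in $H^1(\mathbb T;\mathbb S^k)$ for bounded controls, and free solutions are smooth for $\tau>0$.

They are also analytic in $(\tau,x)$ for $\tau>0$. We recall Angenent's argument [2]. Shift time so that the initial value is smooth. The function $\psi(\tau,x)=\phi(\lambda\tau,x+\nu\tau)$ solves
$$
\psi_\tau=\lambda(\psi_{xx}+|\psi_x|^2\psi)+\nu\psi_x,\qquad \psi(0)=\phi(0).
$$
This problem is polynomial in $(\lambda,\nu,\psi)$. By Schauder theory, its linearization in $\psi$ is an isomorphism $C^{1+\alpha/2,2+\alpha}\to C^{\alpha/2,\alpha}\times C^{2+\alpha}$. The analytic implicit function theorem shows that $(\lambda,\nu)\mapsto\phi(\lambda\tau,x+\nu\tau)$ is analytic near $(1,0)$. This gives the claim.

Take $f=0$ up to a small time $T_0\in(0,T/3)$.

**Step 2: reaching a great circle on $J$.** Lift the free solution to $x\in\mathbb R$ and apply Theorem 2, with $T_0$ as the origin of time. We obtain a smooth free solution on $[T_0,T_1]\times J$, with $T_1<2T/3$. It starts from $\phi(T_0)|_J$, and its final state lies in a great circle $\mathcal C_1$.

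**Step 3: moving along great circles.** The map $\mathbf a\cos\theta+\mathbf b\sin\theta$ solves the free equation whenever $\theta_\tau=\theta_{xx}$.

We use the classical theorem that, on a bounded interval, every $L^2$ initial state of the heat equation can be driven to zero by boundary controls in any positive time [8]. Let $\theta_0$ be smooth on $J$ and let $\theta_1$ be affine. Apply this theorem on a larger interval to a smooth compactly supported extension of $\theta_0-\theta_1$. Then add $\theta_1$ and restrict to $J$. By interior regularity, this gives a solution of the heat equation on $J$ that goes from $\theta_0$ to $\theta_1$ in any prescribed time and is smooth on the closed time interval.

Pick $q_1\in\mathcal C_1$ and put $q_2=\gamma(0)$. Let $\mathcal C_2$ be a great circle through $q_1$ and $q_2$, and let $\mathcal C_3$ be a great circle containing the image of $\gamma$. Constants and $\gamma|_J$ have affine angle functions. Given $T_1<T_2<T_3<T_4=T$, we can therefore continue the solution on $J$ as follows:

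- along $\mathcal C_1$ to the constant $q_1$ at time $T_2$;
- along $\mathcal C_2$ to the constant $q_2$ at time $T_3$;
- along $\mathcal C_3$ to $\gamma|_J$ at time $T_4$.

Call the resulting map $\psi:[T_0,T]\times J\to\mathbb S^k$. It is continuous, and it is a smooth free solution on each $[T_i,T_{i+1}]\times J$.

**Step 4: extension to the circle.** Put $\phi^0=\phi(T_0)$ and $\phi^4=\gamma$. For $i=1,2,3$, choose any smooth extension $\phi^i:\mathbb T\to\mathbb S^k$ of $\psi(T_i)$.

Fix $i\in\{0,1,2,3\}$. The maps $\psi$, $\phi^i$ and $\phi^{i+1}$ prescribe a continuous map on the boundary of the rectangle $[T_i,T_{i+1}]\times\overline{\mathbb T\setminus J}$. Since $\mathbb S^k$ is simply connected, they extend to a continuous map $g:[T_i,T_{i+1}]\times\mathbb T\to\mathbb S^k$.

Approximate $g$ uniformly by a smooth $\mathbb R^{k+1}$-valued map $h$. After a small correction that is affine in $\tau$, we may assume that $h(T_i)=\phi^i$, $h(T_{i+1})=\phi^{i+1}$ and $|h-g|<1/2$. Choose $\rho\in C_c^\infty(\operatorname{int}J;[0,1])$ equal to $1$ near $\mathbb T\setminus\omega$, and set
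$$
\phi=\frac{\rho\psi+(1-\rho)h}{|\rho\psi+(1-\rho)h|}.
$$
The numerator is within $1/2$ of $g$, so $\phi$ is smooth. It goes from $\phi^i$ to $\phi^{i+1}$ and equals $\psi$ near $\mathbb T\setminus\omega$.

**Step 5: reading off the control.** On each of the four time intervals, put
$$
f=\phi_\tau-\phi_{xx}-|\phi_x|^2\phi.
$$
This function is bounded and vanishes outside $\omega$. It is orthogonal to $\phi$ because $|\phi|=1$. The map $\phi$ is continuous at the times $T_i$. It is therefore the solution of (1) with initial value $\phi_0$ and control $f$, and it satisfies $\phi(T)=\gamma$. ∎

**Scope.** The proof uses the invariance of great circles under the free equation. It does not cover the Landau–Lifshitz equation with precession or general compact targets. We make no claim about the optimal size of the control as $T\to0$.
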